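\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{assu}{Assumption}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dis}{\operatorname{dis}}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}

\begin{document}

\title{Convergence of mixing times for random walks on\\ critical percolation clusters of high-dimensional finite graphs}
\author{Claude}
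\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the simple random walk on a large critical percolation cluster of a high-dimensional torus, or of the hypercube, has the same scaling limit as the walk on the critical Erd\H{o}s-R\'enyi random graph. The transition densities converge uniformly. The worst-case mixing time, divided by a deterministic quantity of the order of the volume, converges in distribution. These conclusions hold on any sequence of vertex-transitive graphs that satisfies the finite-graph triangle condition and a spectral bound on the two-point function. They are deduced from a scaling limit for the effective resistance metric.
\end{abstract}

\section{Introduction}

Critical percolation on a large finite graph of high dimension is believed to forget the geometry of the graph that carries it. Its largest clusters should resemble those of the critical Erd\H{o}s-R\'enyi random graph, and a random walk on one of them should be unable to tell the difference. In this article we prove the latter statement at the level of scaling limits.

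We first recall the picture for the complete graph on $V$ vertices, with edge probability $V^{-1}(1+\Lambda V^{-1/3})$. Aldous \cite{Ald} showed that the ordered cluster sizes, divided by $V^{2/3}$, converge to a sequence $\xi^\Lambda_1>\xi^\Lambda_2>\dots>0$. With distances divided by $V^{1/3}$, the clusters converge to compact measured spaces $\cM^\Lambda_1,\cM^\Lambda_2,\dots$, each of which is a real tree with finitely many pairs of points identified \cite{ABG,ABGM}. Croydon \cite{Cro12} constructed Brownian motion on these spaces as the limit of the random walks. Croydon, Hambly and Kumagai \cite{CHK} then proved that the mixing time from a root, divided by $V$, converges in distribution.

The examples that motivated \cite{CHK} were the high-dimensional torus and the hypercube. Let $\mathbb{T}_N=(\mathbb{Z}/N\mathbb{Z})^D$. We call this torus \emph{high-dimensional} if either it has nearest-neighbour edges and $D$ is a large enough constant, or $D>6$ and its edges have a large enough fixed range. The order of the mixing time there was found by Heydenreich and van der Hofstad \cite{HH}, building on \cite{KN,NP}. Write $\cC_i$ for the $i$-th largest cluster.

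\begin{thm}[\cite{HH}]
On the high-dimensional torus at $p_c(\mathbb{Z}^D)$, the mixing time of the lazy random walk on $\cC_1$, divided by $V=N^D$, is tight in $(0,\infty)$.
\end{thm}

We identify the limit. Below, $\tmix^q$ is the $L^q$-mixing time from the worst starting point, defined at \eqref{mixdef}, and $\chi(p)$ is the expected size of the cluster of a given vertex.

\begin{thm}\label{examples}
Fix $\Lambda\in\mathbb{R}$ and $q\in[1,\infty]$.

(a) On the high-dimensional torus there are sequences $c_N,w_N$ bounded away from $0$ and $\infty$, and a bounded sequence $w_N'$, none depending on $\Lambda$ or $q$, such that at $p=p_c(\mathbb{Z}^D)(1+(w_N\Lambda+w_N')V^{-1/3})$,
\[(c_NV)^{-1}\tmix^q(\cC_1)\to\tmix^q(\cM_1^\Lambda)\in(0,\infty)\]
in distribution.

(b) On the hypercube $\{0,1\}^N$, if $p$ is chosen so that $2^{-N/3}\chi(p)\to\E\sum_i(\xi_i^\Lambda)^2$, then $2^{-N}\tmix^q(\cC_1)\to\tmix^q(\cM_1^\Lambda)$ in distribution.
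\end{thm}

The closest earlier results concern the clusters rather than the walks. Blanc-Renaudie, Broutin and Nachmias \cite{BBN} obtained the limit of sizes and graph distances on the hypercube, and Blanc-Renaudie and Nachmias \cite{BN} obtained the limit of sizes on the torus. Such limits do not determine the walk, which is governed by effective resistance. On $\mathbb{Z}^D$, where the limit is a tree, the scaling limit of resistances is due to Blanc-Renaudie and Hutchcroft \cite{BH}; see also \cite{CCHS}, and \cite{BCF,RW} for related work on random walks. Our proofs do not use any of these results.

We now describe the general setting. Let $G^N$ be a connected vertex-transitive graph with $V=V_N\to\infty$ vertices and degree $\Omega=\Omega_N$. Regard $\tau_p(u,v)=\PP_p(u\leftrightarrow v)$ as a matrix. It is positive semi-definite, being the expectation of $\sum_A\one_A\one_A^{T}$ over clusters $A$. The constant functions are eigenvectors with eigenvalue $\chi(p)$. Let $\tau_p^\perp(u,v)=\tau_p(u,v)-\chi(p)/V$, and write $\|\cdot\|$ for the $\ell^2$ operator norm. As in \cite{BCHSS1}, fix $\theta>0$ and define $p_c$ by $\chi(p_c)=\theta V^{1/3}$. Fix also an absolute constant $a\in(0,1/40]$ that is small enough for the results of \cite{BCHSS1} to apply.

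\begin{assu}\label{assu}
For all large $N$, the matrix cube of $\tau_{p_c}$ satisfies
\begin{equation}\label{T}
\tau_{p_c}^3(u,v)\le \one_{\{u=v\}}+a\qquad\text{for all }u,v.
\end{equation}
Moreover,
\begin{equation}\label{S}
\sup_{p\le p_c}\|\tau_p^\perp\|=o(V^{1/3}).
\end{equation}
\end{assu}

Condition \eqref{T} is the triangle condition of \cite{BCHSS1}. Condition \eqref{S} says that large clusters spread over the whole graph. On the torus it follows from $N^2\ll V^{1/3}$, that is, from $D>6$.

A cluster carries the graph distance $d$, the effective resistance $R$ given by unit resistors on its open edges, and the counting measure $\#$. The space $\cM^\Lambda_i$ carries a length metric $d$, the corresponding resistance metric $R$, and a non-atomic measure $\mu$ of full support and total mass $\xi_i^\Lambda$. We use the Gromov-Hausdorff-Prohorov topology for both metrics at once. Thus convergence means that the total masses converge, and that there are correspondences whose distortion in each metric tends to $0$ and whose probability under some coupling of the normalized measures tends to $1$.

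Let $X$ be the discrete time simple random walk on a cluster $\cC$, and $\pi$ its stationary law. As in \cite{CHK}, we remove parity effects by setting
\[h_k(u,v)=\frac{\PP_u(X_k=v)+\PP_u(X_{k+1}=v)}{2\pi(v)},\]
and define
\begin{equation}\label{mixdef}
\tmix^q(\cC)=\inf\Big\{k>0:\sup_u\|h_k(u,\cdot)-1\|_{L^q(\pi)}\le1/4\Big\}.
\end{equation}
Brownian motion on $\cM_i^\Lambda$ is the diffusion associated with the resistance metric $R$ and the measure $2\mu$. Its density $h_t$ with respect to $\mu/\xi_i^\Lambda$ defines $\tmix^q(\cM_i^\Lambda)$ in the same way. Our main result is the following.

\begin{thm}\label{main}
Under Assumption \ref{assu}, there are deterministic sequences $m_N,\ell_N,r_N,c_N,w_N$ bounded away from $0$ and $\infty$, and a bounded sequence $w_N'$, with the following property. Let $\Lambda\in\mathbb{R}$ and
\[p=p_c\big(1+(w_N\Lambda+w_N'+o(1))V^{-1/3}\big).\]
Then the statements below hold jointly for any finite set of indices $i$.

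(a) In distribution,
\[\Big(\cC_i,\frac{d}{\ell_NV^{1/3}},\frac{R}{r_NV^{1/3}},\frac{\#}{m_NV^{2/3}}\Big)\to(\cM^\Lambda_i,d,R,\mu).\]

(b) The spaces in (a) can be coupled, and embedded in a common space isometrically for their resistance metrics, so that the following holds almost surely. Whenever $u_N,v_N\in\cC_i$ converge to $u,v$, the walk $(X_{\lfloor c_NVt\rfloor})_{t\ge0}$ from $u_N$ converges in law to Brownian motion from $u$, and
\[h_{\lfloor c_NVt_N\rfloor}(u_N,v_N)\to h_t(u,v)\qquad\text{whenever }t_N\to t>0.\]

(c) For each $q\in[1,\infty]$, $(c_NV)^{-1}\tmix^q(\cC_i)\to\tmix^q(\cM_i^\Lambda)\in(0,\infty)$ in distribution.
\end{thm}

\begin{rem}
The normalizing sequences are given by explicit subcritical expectations; see \eqref{constants}. For tori of fixed dimension we do not prove that they converge. Also, since $a$ must be small, we do not cover the nearest-neighbour torus in every dimension $D\ge11$.
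\end{rem}

Following \cite{BBBSW,BBSW,BBN}, we build critical clusters by adding edges between barely subcritical ones. This strategy requires the number of edges between two large clusters to be asymptotically proportional to the product of their sizes. At bounded degree the constant of proportionality records how neighbouring clusters avoid one another, so the usual diagrammatic bounds are not sharp.

Our main observation is that they need not be. We first bound the number of edges from above, losing a constant factor. This bound puts the Hilbert-Schmidt norm of the relevant mean offspring matrix below $\sqrt2$, so at most one eigenvalue can be near $1$. The resulting spectral gap forces asymptotic proportionality at later times. We can then couple the model with the complete graph, and compare resistances by a law of large numbers.

Section \ref{prelim} collects estimates in the critical window. Section \ref{contacts} proves the proportionality just described. Part (a) of Theorem \ref{main} is proved in Section \ref{geometry}, and parts (b) and (c) in Section \ref{mixing}. Section \ref{exsec} contains the examples. Two estimates on intrinsic balls are proved in the Appendix.

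\section{Estimates in the critical window}\label{prelim}

\subsection{Notation and basic bounds}

Assumption \ref{assu} is in force until the end of Section \ref{mixing}. Open each edge at an independent exponential time of rate $1/\Omega$, so that time $\beta$ corresponds to $p=1-e^{-\beta/\Omega}$. Let $\beta_c$ correspond to $p_c$, and note that $p_c\le a$ by \eqref{T}. We write $\omega_\lam$ for the configuration at time $\beta_c+\lam V^{-1/3}$, and $C_\lam(v)$, $\tau_\lam$, $\chi_\lam$ for the associated cluster, two-point matrix and susceptibility.

Unless stated otherwise, $\lam$ ranges over a bounded set, on which all estimates are uniform. Constants $C$ may depend on this set, but not on $N$ or on the parameter $L\ge1$ used below. We abbreviate `with probability tending to one' to w.h.p.

Let $J$ be the adjacency matrix of $G^N$ divided by $\Omega$. For a function $g$ and a set $A$, put $g(A)=\sum_{u\in A}g(u)$. Define the \emph{mass} of a set and the \emph{contact} of two disjoint sets by
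\[x_A=V^{-2/3}|A|,\qquad K(A,B)=V^{-1/3}\langle\one_A,J\one_B\rangle.\]
Thus clusters $A$ and $B$ merge at rate $K(A,B)$ per unit of $\lam$. For a cluster $A$, let $y_A$ be $V^{-2/3}$ times the sum of its open degrees. In Sections \ref{prelim}--\ref{geometry}, \emph{distances and resistances in percolation configurations are multiplied by $V^{-1/3}$}. Finally, summing over the clusters of $\omega_\lam$, set
\[\sigma_k(\lam)=\sum_Ax_A^k,\qquad s(\lam)=\E\sigma_2(\lam)=V^{-1/3}\chi_\lam.\]

By \cite[Theorem 1.3]{BCHSS1}, the largest mass in $\omega_\lam$ is tight in $(0,\infty)$, and
\begin{equation}\label{tail}
s(\lam)\le C,\qquad \PP(|C_\lam(v)|\ge k)\le Ck^{-1/2}\quad(k\ge1).
\end{equation}
(For $k$ of order $V^{2/3}$ or larger, the second bound follows from the first.) By monotonicity these bounds also hold at all earlier times, as does their consequence
\begin{equation}\label{small}
\E\sum_{A:\,x_A<\eta}x_A^2\le C\sqrt\eta.
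\end{equation}

We use the BK inequality freely, together with the following inequalities of Aizenman and Newman \cite{AN} (see \cite{BCHSS1} for finite graphs). They hold at every time. Here $\chi'=d\chi/d\beta$ and $\nabla=\max_{u\ne v}\tau^3(u,v)$.
\begin{gather}
\sum_w\PP(u,v\in C(w))\le\chi\,\tau^2(u,v),\qquad \E\sigma_3\le s^3,\qquad\E\sigma_k\le C_ks^{2k-3}\quad(k\ge2),\label{tree}\\
(1-\nabla)\chi^2\le\chi'\le\chi^2.\label{diff}
\end{gather}
Integrating \eqref{diff} gives $1-o(1)\le\beta_c\le(1-a)^{-1}$ and
\begin{equation}\label{sL}
\theta^{-1}+(1-a)L\le s(-L)^{-1}\le\theta^{-1}+L.
\end{equation}

We need three more elementary bounds. The first is of a type going back to \cite{DN}:
\begin{equation}\label{CR}
\E\sigma_3\ge\beta(\chi'/\chi^2)^2s^3.
\end{equation}
To see it, let $U$ be the $\beta$-derivative of the log-likelihood of the graph $C(v)$. This is a stopped sum of centred variables, one for each of the at most $\Omega|C(v)|$ edges examined when $C(v)$ is explored. Each has variance $(1-p)/(\Omega^2p)\le(\Omega\beta)^{-1}$. Hence $(\chi')^2=(\E[|C(v)|U])^2\le\E[|C(v)|^2]\chi/\beta$, which is \eqref{CR}.

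Next, let $l(u,v)$ be the rescaled length of the longest self-avoiding open path from $u$ to $v$, or $0$ if there is none. Marking $k$ vertices in order along this path, with repetitions allowed, and applying BK, we obtain
\begin{equation}\label{paths}
V^{-4/3}\sum_{u,v}\E\, l(u,v)^k\le k!\,s^{k+1}.
\end{equation}

Lastly, if $F(A)/|A|$ is a non-negative increasing function of the graph $A$, then
\begin{equation}\label{var}
\Var\Big(\sum_AF(A)\Big)\le\E\sum_AF(A)^2.
\end{equation}
Indeed, given one cluster, the cluster of a vertex outside it is stochastically dominated by an unconditioned cluster. So $\E\sum_{A\ne B}F(A)F(B)\le(\E\sum_AF(A))^2$.

Condition \eqref{S} is used only through the next lemma.

\begin{lem}\label{flat}
Fix $k\ge4$. Let $P$ be a product, in any order, of $\tau_{\lam_1},\dots,\tau_{\lam_k}$ and any number of copies of $J$. Uniformly over $u,v$ and all $\lam_j\le0$,
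\[V\,P(u,v)=\prod_j\chi_{\lam_j}+o(V^{k/3}).\]
\end{lem}
\begin{proof}
For each factor $\tau$ we have $\tr[(\tau^\perp)^4]\le\|\tau^\perp\|\tr[\tau^3]=o(V^{4/3})$. Subtracting $V^{-1}\prod_j\chi_{\lam_j}$ from the entries of $P$ replaces every $\tau$ by $\tau^\perp$. Write the resulting matrix as $P_1P_2$, with at least two factors $\tau^\perp$ in each part. Since $\|J\|=1$, H\"older's inequality for Schatten norms gives $\|P_1\|_{\rm HS}\|P_2\|_{\rm HS}=o(V^{k/3})$. By transitivity the rows of $P_1$ all have the same norm, as do the columns of $P_2$. Now apply Cauchy-Schwarz.
\end{proof}

\subsection{Barely subcritical clusters}

We say that a statement holds \emph{for slow $L$} if there is a sequence $L_N^*\to\infty$ such that it holds whenever $L=L_N\to\infty$ and $L_N\le L_N^*$. We often use the following diagonal argument: an error that tends to zero in probability, uniformly for $L$ in bounded sets, is w.h.p.\ at most $e^{-L}$ for slow $L$. An estimate holds \emph{for macroscopic clusters} if, for each fixed $\delta>0$, it holds simultaneously for all clusters of mass at least $\delta$.

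Let $\eta$ be a deterministic number within constant factors of $L^{-6}$. A cluster of $\omega_{-L}$ is a \emph{blob} if its mass is at least $\eta$, and is \emph{small} otherwise. We label the blobs by decreasing mass and write $x_i$, $y_i$, $K_{ij}$ for their masses, degree sums and contacts, with $K_{ii}=0$. Put $\bar\sigma_k=\sum_ix_i^k$.

An edge of $\omega_\lam\setminus\omega_{-L}$ is \emph{new}. A new edge joining two distinct blobs is a \emph{link}, and $\cG$ is the multigraph formed by the blobs and links. Given $\omega_{-L}$, pairs $i,j$ are linked independently with probabilities $1-e^{-(L+\lam)K_{ij}}$. Given $\omega_\lam$, each open edge is new with probability at most $CLV^{-1/3}$.

The following lemma is proved in the Appendix.

\begin{lem}\label{balls}
(a) For slow $L$, w.h.p.\ every blob has diameter at most $L^{-3/4}$.

(b) For $\delta>0$, consider the $d$-balls of radius $\delta$ in clusters of $\omega_\lam$ of mass at least $\delta$. The smallest of their masses is bounded away from zero in probability.
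\end{lem}

\begin{lem}\label{blobs}
For slow $L$, we have $\bar\sigma_2=s(-L)+O_P(L^{-5/2})$ and $\bar\sigma_3=(1+o_P(1))\E\sigma_3(-L)$. Moreover, w.h.p.\ $x_i\le L^{-5/4}$ and $y_i\le6x_i$ for every blob.
\end{lem}
\begin{proof}
By \eqref{tree}, \eqref{sL} and \eqref{var}, the two sums have variances $O(L^{-5})$ and $O(L^{-9})$. By \eqref{small}, omitting small clusters changes their means by $O(L^{-3})$ and $O(L^{-9})$. Since $\E\sigma_3(-L)\ge L^{-3}/C$ by \eqref{CR}, the first two claims follow. The bound on $x_i$ follows from $\E\sigma_6(-L)\le CL^{-9}$.

If a cluster has $k$ vertices and at least $3k$ open edges, its exploration finds $3k$ open edges within $\Omega k$ queries. As $p\Omega\le2$, this has probability at most $e^{-k/C}$. A union bound over starting vertices and $k\ge\eta V^{2/3}$ completes the proof.
\end{proof}

We next show that small clusters can be discarded. Condition on one or two given graphs being clusters of $\omega_{-L}$, and let $I$ be one of them. Say that $v$ is \emph{attached} to $I$ if $v\in I$, or if an $\omega_\lam$-open path runs from $I$ to $v$ and avoids the given clusters after its first vertex. That path starts with a new edge and continues on edges unaffected by the conditioning. Therefore
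\begin{equation}\label{attach}
\E[\text{mass attached to }I]\le x_I\big(1+(L+\lam)s(\lam)\big)\le CLx_I.
\end{equation}
By BK, these bounds multiply when we count pairs of vertices attached by edge-disjoint paths.

\begin{lem}\label{trunc}
For slow $L$, the following hold.

(a) Only $o_P(V^{4/3})$ pairs $(u,v)$ are joined by a self-avoiding $\omega_\lam$-open path that meets a small cluster.

(b) For macroscopic clusters $A$ of $\omega_\lam$, the heaviest component $A'$ of $\cG$ inside $A$ satisfies $x_A-x_{A'}=o_P(1)$ and $y_A-\sum_{i\in A'}y_i=o_P(1)$.

(c) For distinct macroscopic clusters $A,B$ of $\omega_\lam$, we have $K(A,B)=\sum K_{ij}+o_P(1)$, where the sum is over blobs $i$ in $A$ and $j$ in $B$.
\end{lem}
\begin{proof}
(a) If the path meets a small cluster $I$, then its portions before the first visit and after the last visit attach $u$ and $v$ to $I$ disjointly. By \eqref{attach} and \eqref{small}, the expected number of pairs is at most $CL^2\sqrt\eta\,V^{4/3}\le CL^{-1}V^{4/3}$.

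(b) Every pair in $A$ that does not lie in a single component of $\cG$ is counted in (a). Hence $x_A(x_A-x_{A'})=o_P(1)$. Conditioning on the edges at $v$ gives
\begin{equation}\label{deg}
\E[\deg(v)^k|C(v)|]\le\E\deg(v)^k+\chi\,\E\deg(v)^{k+1}.
\end{equation}
Taking $k=2$ shows that $V^{-2/3}\sum_{v\in A}\deg(v)^2=O_P(1)$ for macroscopic $A$. By Cauchy-Schwarz, the vertices of $A\setminus A'$ contribute $o_P(1)$ to $y_A$. New edges contribute $O_P(LV^{-1/3})$.

(c) Given that $I$ is a cluster of $\omega_{-L}$, the sum of $x_{I'}K(I,I')$ over the other clusters $I'$ has mean at most $x_Is(-L)$. Hence, by \eqref{attach},
\[\E\sum_{A\ne B}x_Ax_B\sum_{\substack{I\subset A,\ I'\subset B\\ I\text{ small}}}K(I,I')\le CL^2\,\E\sum_{\substack{I\ne I'\\ I\text{ small}}}x_Ix_{I'}K(I,I')\le CL\sqrt\eta\to0.\qedhere\]
\end{proof}

\section{Contacts between large clusters}\label{contacts}

\subsection{An upper bound}

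The first step is to bound all contacts at once, at the cost of a constant factor.

\begin{propn}\label{upper}
Let $\lam\le0$. For distinct macroscopic clusters $A,B$ of $\omega_\lam$,
\[K(A,B)\le(1-a)^{-4}x_Ax_B+o_P(1).\]
\end{propn}
\begin{proof}
In this proof $L>|\lam|$ is a constant. Put $\tau=\tau_{-L}$, $\chi=\chi_{-L}$, $\eps=(L+\lam)V^{-1/3}$ and $T=\eps J\tau$. By \eqref{sL}, $\eps\chi\le(1-a)^{-1}$.

Fix a vertex $b$, condition on $B=C_\lam(b)$, and let $g\ge0$ be a function on the vertices that is determined by $B$. For $o\notin B$, explore $A=C_\lam(o)$ as follows. Start from the set $S=C_{-L}(o)$. While there is an untested edge $uv$ with $u\in S$ and $v\notin S\cup B$, test whether it is new, and if so add $C_{-L}(v)$ to $S$. The procedure ends with $S=A$.

Given the past, a test succeeds with probability at most $\eps J(u,v)$. Independently, $C_{-L}(v)$ is a percolation cluster in the complement of $S\cup B$. So the increment of $g(S)$ has conditional mean at most $\eps J(u,v)(\tau g)(v)$, and conditional second moment at most $\eps J(u,v)W(v)$. Here $W(v)$ is the second moment of $g(C_{-L}(v))$ in an independent configuration, with $g$ held fixed. The conditional means sum to at most $(Tg)(A)$. Thus
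\[g(A)\le (Tg)(A)+g(C_{-L}(o))+Z,\]
where $Z$ is the final value of a martingale and
\[\E[Z^2\mid B]\le\eps\sum_{u,v}\tau_\lam(o,u)J(u,v)W(v).\]
Summing over $o$ and using \eqref{tree}, we find
\begin{equation}\label{onestep}
\sum_{o\notin B}\E\big[(g(A)-(Tg)(A))_+^2\mid B\big]\le2(1+\eps\chi_\lam)\sum_vW(v)\le CL\chi\langle g,\tau^2g\rangle.
\end{equation}

Apply this to $g_j=V^{-1/3}T^jJ\one_B$ for $j=0,1,2,3$. By \eqref{tree} and Lemma \ref{flat},
\[\sum_b\E\langle g_j,\tau^2g_j\rangle\le V^{-2/3}\chi_\lam\tr\big[J(T^j)^{*}\tau^2T^jJ\tau_\lam^2\big]\le CV^{-2/3}\chi_\lam^3\chi^2+o(V).\]
Summing \eqref{onestep} over $b$ and multiplying by $V^{-4/3}$ therefore gives
\begin{equation}\label{fourstep}
\E\sum_{A\ne B}x_Ax_B\big(g_j(A)-g_{j+1}(A)\big)_+^2\le CLs(-L)^3+o(1)\le CL^{-2}+o(1).
\end{equation}
Now $g_0(A)=K(A,B)$, while Lemma \ref{flat} gives $g_4(A)=((\eps\chi)^4+o(1))x_Ax_B$ uniformly in $A$ and $B$. Apply Markov's inequality to \eqref{fourstep}, let $N\to\infty$, and then let $L\to\infty$.
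\end{proof}

\subsection{Asymptotic proportionality}

Take $L$ slow. By Proposition \ref{upper}, the diagonal argument and Lemma \ref{blobs}, w.h.p.\ the blobs satisfy
\begin{equation}\label{good}
K_{ij}\le(1-a)^{-5}x_ix_j,\qquad L\bar\sigma_2\le(1-a)^{-2},\qquad x_i\le L^{-5/4},\qquad y_i\le6x_i.
\end{equation}
We work on this event, which is determined by $\omega_{-L}$. Define the symmetric matrix $M_{ij}=LK_{ij}$. The conditional probability that $i$ and $j$ are linked is $(1+o(1))M_{ij}$, uniformly in $i,j$.

\begin{lem}\label{harm}
Let $f=(f_i)$ be determined by $\omega_{-L}$ and satisfy $|f_i|\le Cx_i$. Then $f(A)-(Mf)(A)=o_P(1)$ for macroscopic components $A$ of $\cG$. If $f=f^B$ is also allowed to depend on a set $B$ of blobs, then $f^B(A)-(Mf^B)(A)=o_P(1)$ for distinct macroscopic components $A,B$.
\end{lem}
\begin{proof}
We prove the second statement; for the first, take $B=\emptyset$ and omit the sum over $b$ below. Condition on $\omega_{-L}$ and on the component $B$ of a blob $b$. Explore the component $A$ of a blob $o\notin B$ by processing discovered blobs one at a time. When $i$ is processed, reveal its links to the undiscovered blobs outside $B$.

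The sum of $f$ over the blobs found at this step has conditional variance at most $C\sum_jM_{ij}x_j^2\le CL^{-5/4}x_i$. Its conditional mean differs from $(Mf)_i$ by at most
\[C\sum_{j\in A\cup B}M_{ij}x_j+o(1)\sum_jM_{ij}x_j\le Cx_i\big(L^{-1/4}(x_A+x_B)+o(1)\big).\]
Since $|f_o|\le CL^{-5/4}$ and the largest mass in $\omega_\lam$ is tight, it follows that
\[f(A)-(Mf)(A)=Z_{o,b}+o_P(1)\]
uniformly in $o,b$. Here $Z_{o,b}$ is the final value of a martingale, and its conditional second moment is at most $CL^{-5/4}$ times the conditional mean of $x_A$. Consequently, on the event \eqref{good},
\[\E\sum_{b:\,x_B\ge\delta}\ \sum_{o\notin B}x_ox_bZ_{o,b}^2\le CL^{-5/4}\delta^{-1}\E\sigma_2(\lam)^2\to0,\]
where $\E\sigma_2(\lam)^2$ is bounded by \eqref{tree} and \eqref{var}. For any two components $A,B$ of mass at least $\delta$, the pairs $(o,b)\in A\times B$ have total weight at least $\delta^2$ in this sum. The result follows.
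\end{proof}

\begin{propn}\label{mult}
There are deterministic sequences $\kappa_N$ and $e_N$ such that, for distinct macroscopic clusters $A,B$ of $\omega_\lam$,
\begin{equation}\label{multeq}
K(A,B)=\kappa_Nx_Ax_B+o_P(1),\qquad y_A=e_Nx_A+o_P(1).
\end{equation}
They do not depend on $\lam$. Up to errors $o(1)$, they satisfy $1-a\le\kappa_N\le1$ and $2\le e_N\le\beta_c+\beta_c^2$.
\end{propn}
\begin{proof}
On the event \eqref{good},
\[\|M\|_{\rm HS}\le(1-a)^{-5}L\bar\sigma_2\le(1-a)^{-7}\le1.2.\]
Let $\phi$ be a non-negative eigenvector for the Perron eigenvalue of $M$. Since that eigenvalue has maximal modulus, the norm of $M$ on $\phi^\perp$ is at most $1.2/\sqrt2<0.9$.

Suppose $|g_i|\le Cx_i$, and put $c(g)=\langle g,\phi\rangle/\langle x,\phi\rangle$, so that $|c(g)|\le C$. The vector $g-c(g)x$ lies in $\phi^\perp$. Hence there is a vector $f$ with
\[f-Mf=g-c(g)x,\qquad\|f\|_2\le C\|x\|_2.\]
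By \eqref{good}, $|(Mf)_i|\le CLx_i\|x\|_2\|f\|_2\le Cx_i$, and so $|f_i|\le Cx_i$. Lemma \ref{harm} now yields
\begin{equation}\label{lln}
g(A')=c(g)x_{A'}+o_P(1)
\end{equation}
for macroscopic components $A'$ of $\cG$, where $g$ may depend on another such component $B'$.

Take $g_i=x_{B'}^{-1}\sum_{j\in B'}K_{ij}$. By the symmetry of $K$, we have $x_{B'}c(g)=\psi(B')$, where $\psi=K\phi/\langle x,\phi\rangle$. As $0\le\psi_i\le Cx_i$, we may also apply \eqref{lln} to $\psi$. This gives
\[K(A',B')=x_{A'}\psi(B')+o_P(1)=c(\psi)x_{A'}x_{B'}+o_P(1).\]
Likewise $\sum_{i\in A'}y_i=c(y)x_{A'}+o_P(1)$. Let $A',B'$ be the components supplied by Lemma \ref{trunc}(b). In the sum of Lemma \ref{trunc}(c), the terms outside $A'\times B'$ total at most $C(x_Ax_B-x_{A'}x_{B'})=o_P(1)$. We have thus proved \eqref{multeq} with the random coefficients $\tilde\kappa=c(\psi)$ and $\tilde e=c(y)$, which do not depend on $\lam$.

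It remains to make the coefficients deterministic. Keep $\tilde\kappa$ and $\tilde e$, and replace $L$ by a slower sequence, for which w.h.p.\ all distinct blobs satisfy
\[K_{ij}=(\tilde\kappa+o(1))x_ix_j,\qquad y_i=(\tilde e+o(1))x_i.\]
For this sequence, $(Mx)_i=(\tilde\kappa L\bar\sigma_2+o(1))x_i$. Apply Lemma \ref{harm} with $f=x$ to the largest component at $\lam=0$, whose mass is bounded away from zero in probability. We get $\tilde\kappa L\bar\sigma_2=1+o_P(1)$. By Lemma \ref{blobs}, we may therefore take
\begin{equation}\label{kappa}
\kappa_N=(Ls(-L))^{-1}.
\end{equation}
Similarly, $Y=\sum_ix_i(y_i\wedge6x_i)$ equals $(\tilde e+o_P(1))s(-L)$, and has variance $O(L^{-5})$ by \eqref{var}. So we may take $e_N=\E Y/s(-L)$.

The bounds on $\kappa_N$ follow from \eqref{sL}. The upper bound on $e_N$ follows from \eqref{deg} with $k=1$, and the lower bound holds because blobs are connected.
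\end{proof}

To study resistances we also need to know where the links are attached. Set $\nu=\kappa_N(L+\lam)$. Given $\omega_{-L}$, let $\cG^*$ be the multigraph with independent Poisson$(\nu x_ix_j)$ numbers of edges between distinct blobs. Give each of its edges two independent endpoints, uniformly distributed in the respective blobs.

\begin{cor}\label{links}
For slow $L$, there is a coupling under which w.h.p.\ $\cG=\cG^*$ and corresponding endpoints are within distance $e^{-L}$ inside their blobs.
\end{cor}
\begin{proof}
By the diagonal argument, it suffices to treat bounded $L$ with an error $o_P(1)$. The blobs are then macroscopic, and their number is tight. By Proposition \ref{mult} and the Poisson approximation of the binomial law, the numbers of edges can be made to agree w.h.p. Given these numbers, the links between blobs $A$ and $B$ are, up to an error $o_P(1)$ in total variation, independent uniform choices among the edges joining $A$ to $B$.

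Now take a slow sequence $L'$, and consider the blobs of $\omega_{-L'}$, which we call sub-blobs. By Lemma \ref{trunc} with $\lam=-L$, they account for all but $o_P(1)$ of $x_A$, $x_B$ and $K(A,B)$. By Proposition \ref{mult}, their contacts are $(\kappa_N+o_P(1))x_ix_j$, uniformly. So a uniform edge between $A$ and $B$ can be coupled with a uniform element of $A\times B$ in such a way that, with probability $1-o_P(1)$, both lie in the same pair of sub-blobs. Sub-blobs have diameter $o_P(1)$ by Lemma \ref{balls}(a).
\end{proof}

\section{Convergence of the clusters}\label{geometry}

\subsection{Masses}

We use the following result of Aldous \cite[Proposition 4]{Ald}. Join points of masses $x_i$ independently with probabilities $1-e^{-\nu x_ix_j}$, and let $\bar\sigma_k=\sum_ix_i^k$. If
\[\bar\sigma_3/\bar\sigma_2^3\to1,\qquad \nu-1/\bar\sigma_2\to\Lambda,\qquad \max_ix_i/\bar\sigma_2\to0,\]
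then the ordered component masses converge in distribution to $(\xi_i^\Lambda)_{i\ge1}$.

For slow $L$, define
\[\alpha_N=\frac{\E\sigma_3(-L)}{s(-L)^3},\qquad\gamma_N=\kappa_NL-\frac1{s(-L)},\qquad\Lambda_N(\lam)=\alpha_N^{-2/3}(\kappa_N\lam+\gamma_N).\]
By \eqref{tree} and \eqref{CR}, $(1-a)^2-o(1)\le\alpha_N\le1$.

\begin{propn}\label{masses}
For slow $L$, the sequence $\gamma_N$ is bounded. Along any subsequence on which $\Lambda_N(\lam_N)\to\Lambda$, the ordered masses of $\omega_{\lam_N}$, multiplied by $\alpha_N^{1/3}$, converge in finite-dimensional distributions to $(\xi_i^\Lambda)_{i\ge1}$.
\end{propn}
\begin{proof}
The law of $\cG^*$ is unchanged if we replace $x_i$ by $\alpha_N^{1/3}x_i$ and $\nu$ by $\alpha_N^{-2/3}\nu$. By Lemma \ref{blobs}, the first and third of Aldous' conditions then hold in probability. Also $1/\bar\sigma_2=1/s(-L)+O_P(L^{-1/2})$, so the quantity in the second condition becomes $\Lambda_N(\lam)+o_P(1)$. By Corollary \ref{links} and Lemma \ref{trunc}(b), the ordered masses of $\cG^*$ and $\omega_\lam$ differ by $o_P(1)$.

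Suppose that $\gamma_N\to\pm\infty$ along a subsequence. The largest mass of $\cG^*$ is stochastically increasing in $\nu$, and $\xi_1^\Lambda$ tends in probability to $\infty$ or $0$ as $\Lambda\to\pm\infty$. The largest mass of $\omega_0$ would then fail to be tight in $(0,\infty)$. Hence $\gamma_N$ is bounded, and Aldous' result gives the convergence.
\end{proof}

We now fix $\alpha_N$ and $\gamma_N$ using one slow sequence. The proposition shows that every slower sequence also satisfies $\kappa_NL-1/s(-L)=O(1)$. Thus, for slow $L$, w.h.p.
\begin{equation}\label{crit}
\nu\bar\sigma_2=1+O(1/L).
\end{equation}

\subsection{Distances and resistances}

Let $\rho$ stand for either $d$ or $R$. In a network with arbitrary edge lengths, $\rho(u,v)$ is increasing and homogeneous of degree one in these lengths, and $1$-Lipschitz in each of them. For $R$, the last property holds because a unit current sends at most one unit through any edge.

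Identifying two vertices $z,z'$, or joining them by an edge, lowers $\rho(u,v)$ by at most $\rho(z,z')$. For $R$, this follows from the triangle inequality and the standard formula for the resistance after identification,
\begin{equation}\label{fuse}
R(u,v)-\frac{\big(R(u,z')+R(v,z)-R(u,z)-R(v,z')\big)^2}{4R(z,z')}.
\end{equation}

For a cluster $A$ of $\omega_{-L}$, put
\[F(A)=V^{-4/3}\sum_{u,v\in A}\rho(u,v),\qquad b^\rho=s(-L)^{-2}\,\E\sum_AF(A).\]
Marking an edge on a geodesic and using BK gives $b^d\le p\Omega\le\beta$. The unscaled resistance is at least the number of open pivotal edges. By Russo's formula, the expectation of this number, summed over $v$, is $p\Omega\chi'/(1-p)\ge\beta\chi'$. Hence, with all quantities evaluated for $\omega_{-L}$,
\begin{equation}\label{bbound}
\beta(1-\nabla)\le b^R\le b^d\le\beta.
\end{equation}

\begin{lem}\label{mean}
For slow $L$, the sum of $F$ over the blobs is $(b^\rho+o_P(1))s(-L)^2$.
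\end{lem}
\begin{proof}
Write $s=s(-L)$ and $H_k(A)=V^{-4/3}\sum_{u,v\in A}l(u,v)^k$. Since $\rho\le l$, we have $F(A)\le x_AH_2(A)^{1/2}$ and $F(A)^2\le x_A^3H_4(A)^{1/2}$. Cauchy-Schwarz, \eqref{small}, \eqref{tree} and \eqref{paths} then give
\[\E\sum_{A\text{ small}}F(A)\le Cs^3,\qquad\E\sum_AF(A)x_A^{1/2}\le Cs^3,\qquad\E\sum_AF(A)^2\le Cs^7.\]

Given that $A$ is a cluster, the rest of $\omega_{-L}$ can be obtained by deleting the vertices of $A$ from an independent configuration. Deletion affects a pair $u,v$ only if a self-avoiding open path between them meets $A$. By BK, the expected number of such pairs is at most $|A|\chi^2=V^{4/3}x_As^2$. If an affected pair remains connected, its new value of $\rho$ is at most its old value of $l$. By Cauchy-Schwarz and \eqref{paths}, the conditional mean of $\sum_{B\ne A}F(B)$ is therefore at most $b^\rho s^2+(2s^5x_A)^{1/2}$. It follows that
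\[\Var\Big(\sum_AF(A)\Big)\le Cs^7+Cs^{11/2}=o(s^4),\]
which completes the proof.
\end{proof}

Let $\rho_{\cG}(u,v)$ be the unscaled distance or resistance between the blobs of $u$ and $v$ in $\cG$, where each link has length one. The \emph{surplus} of a connected multigraph is its number of edges outside a spanning tree.

\begin{propn}\label{metric}
Let $L$ be slow and $S$ fixed. For macroscopic clusters $A$ of $\omega_\lam$ such that $A'$ has surplus at most $S$, all but a proportion $o_P(1)$ of the pairs $u,v\in A$ satisfy
\[\rho(u,v)=(1+o_P(1))\,b^\rho s(-L)\rho_{\cG}(u,v)+o_P(1),\]
with errors that are uniform over these pairs.
\end{propn}
\begin{proof}
Write $s=s(-L)$. Let $\cN\subset\omega_\lam$ be the network formed by the links and the $\omega_{-L}$-open edges of the blobs.

\emph{Step 1: reduction to $\cN$.} Call a new edge a \emph{chord} if both its ends lie in one blob. Let $|e|$ be the $\omega_{-L}$-distance between the ends of a chord $e$. Mark two vertices on a geodesic from $z$ to $z'$, and join a further vertex of the cluster to this geodesic. By BK, in $\omega_{-L}$,
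\[\E\big[|C(z)|\,(V^{1/3}d(z,z'))^2;\,z\leftrightarrow z'\big]\le C\chi\,\tau^4(z,z').\]
Together with \eqref{attach} and Lemma \ref{flat}, this gives
\begin{equation}\label{chords}
\E\sum_Ax_A\sum_{\text{chords }e\text{ in }A}|e|^2\le CL^2V^{-5/3}\chi_{-L}\tr[J\tau_{-L}^4]\le CL^{-3}.
\end{equation}

Let $\mathcal{B}(u,v)$ be the union of the self-avoiding $\omega_\lam$-open paths from $u$ to $v$. Edges outside this set do not affect $\rho(u,v)$. By BK, its expected number of edges, summed over $u,v$, is at most $CV\chi_\lam^2$. Its expected number of new edges, summed in the same way, is thus at most $CLV^{4/3}$. Using Lemma \ref{trunc}(a), we see that for all but $o_P(V^{4/3})$ pairs, $\mathcal{B}(u,v)$ lies in $\cN$ apart from at most $L^2$ chords. Adding these to $\cN$ one at a time, and applying Cauchy-Schwarz and \eqref{chords}, we obtain
\[0\le\rho_{\cN}(u,v)-\rho(u,v)\le L\Big(\sum_{\text{chords }e\text{ in }A}|e|^2\Big)^{1/2}=O_P(L^{-1/2}).\]

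\emph{Step 2: paths of blobs.} Consider a self-avoiding path in $\cG^*$ with $k$ interior blobs. Its \emph{weight} is the sum, over these blobs, of the value of $\rho$ within the blob between the entry and exit points. Condition on $\omega_{-L}$. Choose a blob with probability $x_i^2/\bar\sigma_2$, and let $Z$ be the value of $\rho$ between two independent uniform vertices of it. By Lemmas \ref{balls}(a) and \ref{mean}, w.h.p.\ $Z$ takes values in $[0,L^{-3/4}]$, and its conditional mean is $\bar Z=(b^\rho+o_P(1))s$.

Let $Z_1,Z_2,\dots$ be conditionally independent copies of $Z$. Sum over sequences of blobs, and then drop the requirement that they are distinct. The conditional expected number of paths whose weight differs from $k\bar Z$ by more than $L^{-1/8}$ is then at most
\[\nu\bar\sigma_1^2(\nu\bar\sigma_2)^k\,\PP\big(|Z_1+\dots+Z_k-k\bar Z|>L^{-1/8}\bigm|\omega_{-L}\big).\]
For $k\le L$, the prefactor is bounded by a power of $L$, by \eqref{crit} and $\bar\sigma_1\le\bar\sigma_2/\eta$. By Hoeffding's inequality, the probability is at most $2\exp(-2L^{1/4})$. So w.h.p.\ there is no such path with $k\le L$.

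Longer paths, and cycles, can be cut into pieces of this kind. Corollary \ref{links} allows us to pass to the true endpoints, at a cost of $2e^{-L}$ per blob. Since $b^\rho s$ has order $1/L$, every self-avoiding path or cycle in $\cG$ with $k$ links has weight
\begin{equation}\label{weight}
(1+o_P(1))\,b^\rho sk+o_P(1),
\end{equation}
uniformly. Including the length $V^{-1/3}$ of each link does not alter this estimate.

\emph{Step 3: reduction to $\cG$.} Take $u,v$ in the blobs of $A'$. Repeatedly delete leaves of $A'$ that contain neither $u$ nor $v$. This changes neither $\rho_\cN(u,v)$ nor $\rho_\cG(u,v)$. Call a remaining blob \emph{special} if it contains $u$ or $v$, or has degree at least three. The special blobs have total degree at most $6S+4$.

In each special blob, identify the endpoints of the remaining links with one another, and with $u$ and $v$ if these are present. This changes $\rho_\cN(u,v)$ by at most $C(S+1)L^{-3/4}$. By the series law, the result is equivalent to a network on the special blobs with at most $3S+2$ edges, whose lengths are given by \eqref{weight}. The same network, with each length replaced by the corresponding number $k$ of links, computes $\rho_\cG(u,v)$. Monotonicity, homogeneity and the Lipschitz property complete the proof.
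\end{proof}

\subsection{Proof of Theorem \ref{main}(a)}

We compare $G^N$ with the complete graph on $V$ vertices, whose objects we mark with a hat. For the complete graph at time $\beta=1+(\Lambda+o(1))V^{-1/3}$, statement (a) is known with $m_N=\ell_N=r_N=1$, and the surpluses are tight. Indeed, \cite{ABG,ABGM} prove the convergence of a spanning tree of each component, with its measure and the endpoints of the finitely many remaining edges. Both metrics are continuous functions of these data. For $R$, this follows from \eqref{fuse}; see also \cite[Section 8]{Cro18}.

For the complete graph, $\|\hat\tau^\perp\|\le1$ and $\hat\tau^3(u,v)\le\one_{\{u=v\}}+\hat\chi^3/V$. It therefore satisfies Assumption \ref{assu} when $\theta^3\le a$, and all the preceding results apply to it. We have $\hat\beta_c=1+O(V^{-1/3})$, and we may take $\hat\kappa_N=1$. By \eqref{bbound}, $\hat b^d$ and $\hat b^R$ tend to $1$ along slow sequences.

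Suppose that $\Lambda_N(\lam)\to\Lambda$, where $\lam=\lam_N$. Form the blobs of the complete graph at time $1+\Lambda_N(-L)V^{-1/3}$, with threshold $\alpha_N^{1/3}\eta$. Form its links at time $1+\Lambda_N(\lam)V^{-1/3}$.

For bounded $L$, Proposition \ref{masses} lets us couple the two models so that $\hat x_j-\alpha_N^{1/3}x_j=o_P(1)$, uniformly in $j$. The numbers of blobs then agree w.h.p., since the limiting point process of masses has no fixed atoms \cite{JS}. We also have
\[\Lambda_N(\lam)-\Lambda_N(-L)=\alpha_N^{-2/3}\nu,\]
so the Poisson parameters of the links agree up to $o_P(1)$. By Corollary \ref{links} and the diagonal argument, we can choose a slow sequence $L$, independent of $\Lambda$, and couplings under which w.h.p.
\[\cG=\hat\cG,\qquad\max_j|\hat x_j-\alpha_N^{1/3}x_j|\le e^{-L}.\]
Using this sequence to define $b^d$ and $b^R$, set
\begin{equation}\label{constants}
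m_N=\alpha_N^{-1/3},\qquad\ell_N=\alpha_N^{-2/3}b^d,\qquad r_N=\alpha_N^{-2/3}b^R,\qquad c_N=\tfrac12e_Nm_Nr_N.
\end{equation}
All four sequences are bounded away from $0$ and $\infty$.

Fix $i$. As the limiting masses are distinct, w.h.p.\ the $i$-th heaviest component of $\cG=\hat\cG$ carries all but $o_P(1)$ of the mass of both $\cC_i$ and $\hat\cC_i$. Its surplus is at most that of $\hat\cC_i$, and so is tight. There is a coupling $Q$ of the uniform laws on the two clusters that, with probability $1-o_P(1)$, selects vertices in corresponding blobs. For two pairs $z=(u,\hat u)$ and $w=(v,\hat v)$, put
\[\dis(z,w)=\big|d(u,v)/\ell_N-\hat d(\hat u,\hat v)\big|\vee\big|R(u,v)/r_N-\hat R(\hat u,\hat v)\big|.\]
At the time when its blobs are formed, the complete graph has $\hat s\sim|\Lambda_N(-L)|^{-1}\sim\alpha_N^{2/3}s(-L)$. Apply Proposition \ref{metric} to both models, and use the tightness of the diameter of $\hat\cC_i$. We obtain a sequence $\eps=\eps_N\to0$ such that w.h.p.
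\[(Q\otimes Q)(\dis>\eps)\le\eps^2.\]

We pass from most pairs to all pairs using the lower bound on the mass of balls, as in \cite{ALW}. Let $\mathcal{Z}$ be the set of $z$ with $Q(\dis(z,\cdot)>\eps)\le\eps$, so that $Q(\mathcal{Z})\ge1-\eps$. Fix $\delta>0$. By Lemma \ref{balls}(b), w.h.p.\ every ball of radius $\delta$ in either cluster has uniform measure greater than $2\eps$. In particular, both projections of $\mathcal{Z}$ are $\delta$-dense.

Given $z_1=(u,\hat u)$ and $z_2$ in $\mathcal{Z}$, we can also find $w=(v,\hat v)$ with $d(u,v)\le\delta$ and $\dis(z_1,w)\vee\dis(z_2,w)\le\eps$. Then $\hat d(\hat u,\hat v)\le C\delta+\eps$. Since $R\le d$, the triangle inequality gives $\dis(z_1,z_2)\le C(\delta+\eps)$. The $\delta$-neighbourhood of $\mathcal{Z}$ is thus a correspondence with distortion at most $C(\delta+\eps)$ in both metrics, and with $Q$-measure at least $1-\eps$. As $\delta$ is arbitrary, the convergence in (a) follows from that for the complete graph. The same coupling works for any finite set of indices.

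Finally, since $p=1-\exp(-(\beta_c+\lam V^{-1/3})/\Omega)$, the condition $\Lambda_N(\lam)\to\Lambda$ is equivalent to the condition on $p$ in the theorem, with
\[w_N=\frac{1-p_c}{\Omega p_c}\,\frac{\alpha_N^{2/3}}{\kappa_N},\qquad w_N'=-\frac{1-p_c}{\Omega p_c}\,\frac{\gamma_N}{\kappa_N}.\]
This completes the proof of (a).\qed

\section{Convergence of $L^q$-mixing times}\label{mixing}

The walk is reversible with respect to the degree measure rather than the counting measure, so we begin by comparing the two.

\begin{lem}\label{degree}
In Theorem \ref{main}(a), the measure may be replaced by the one that gives each vertex $v$ mass $\deg(v)/(e_Nm_NV^{2/3})$.
\end{lem}
\begin{proof}
For slow $L$, Proposition \ref{mult} gives $y_j=(e_N+o_P(1))x_j$ uniformly over the blobs. By Lemma \ref{trunc}(b), the blobs account for all but $o_P(1)$ of both measures on $\cC_i$. Their diameters are $o_P(1)$ by Lemma \ref{balls}(a). So the Prohorov distance between the two measures tends to zero in probability, for $d$ and hence also for $R$.
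\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
By Skorohod's representation theorem, we may assume that the convergence in Lemma \ref{degree} is almost sure. Embed the resistance spaces in a common compact space, in which the sets converge in the Hausdorff metric and the measures converge weakly.

Croydon's theorem \cite[Theorems 1.2 and 7.1]{Cro18} states that, under such a convergence of compact resistance spaces with fully supported measures, the associated processes converge in law whenever their starting points converge. The process associated with the metric $R/(r_NV^{1/3})$ and the measure $2\deg/(e_Nm_NV^{2/3})$ is the simple random walk with jump rate $c_NV$. It therefore converges to Brownian motion on $\cM_i^\Lambda$. The law of large numbers for the jump times transfers this to the discrete time walk.

The limiting density is jointly continuous and strictly positive, and converges to stationarity in every $L^q$, by \cite[Corollary 4.3]{CHK}. We also use \cite[Lemma 2.5]{CHK}, which comes from \cite{CH}. It states that the rescaled discrete densities are asymptotically equicontinuous in space, uniformly on compact time intervals in $(0,\infty)$, if the time scale is comparable to the resistance scale times the total degree. This is the case here.

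Now let $u_N\to u$, $v_N\to v$ and $t_N\to t>0$, and let $f\ge0$ be continuous with $f(v)>0$. Write $\pi_N$ for the stationary law on $\cC_i$. Convergence of the processes and measures gives
\[\frac{\int h_{\lfloor c_NVt_N\rfloor}(u_N,\cdot)f\,d\pi_N}{\int f\,d\pi_N}\to\frac{\int h_t(u,\cdot)f\,d\mu}{\int f\,d\mu}.\]
Shrinking the support of $f$ to $v$ and using equicontinuity proves the convergence of densities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
This is the argument of \cite[Theorem 1.4]{CHK}. Put $\pi=\mu/\xi_i^\Lambda$ and
\[\Delta(t)=\sup_u\|h_t(u,\cdot)-1\|_{L^q(\pi)}.\]
Define $\Delta_N(t)$ in the same way from $h_{\lfloor c_NVt\rfloor}$ and $\pi_N$. By compactness, the convergence of densities in (b) is uniform in space. As $\pi_N\to\pi$ and $\pi$ has full support, it follows that $\Delta_N(t)\to\Delta(t)$ for every $t>0$, including when $q=\infty$.

The function $\Delta$ is continuous, and $\lim_{t\to0}\Delta(t)\ge2$ because $\pi$ has no atoms. Subtracting $\min h_t>0$ from the kernel $h_t$ shows that
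\[\Delta(t+t')\le(1-\min h_t)\Delta(t').\]
Thus $\Delta$ tends to $0$ and is strictly decreasing while positive. In particular, it crosses $1/4$ at a single time in $(0,\infty)$. Each $\Delta_N$ is non-increasing, so the crossing times converge.
\end{proof}

\section{Examples}\label{exsec}

Both parts of Assumption \ref{assu} are supplied by the lace expansion of \cite{BCHSS2}. For the high-dimensional torus and the hypercube, \cite[Theorem 1.3 and Section 6]{BCHSS2} show that if $\theta$ is small and $N$ is large, then for all $p\le p_c$,
\begin{equation}\label{lace}
\tau_p^3(u,v)\le\one_{\{u=v\}}+\frac C\Omega+\frac{C\chi(p)^3}{V},\qquad\|\tau_p^\perp\|\le\frac{C}{\operatorname{gap}(J)}.
\end{equation}
Here $\operatorname{gap}(J)$ is the spectral gap of the simple random walk on $G^N$. The second inequality is the infrared bound, maximized over the non-zero Fourier modes.

\subsection{High-dimensional tori}

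The first bound in \eqref{lace} gives \eqref{T} when the degree is large and $\theta$ is small. Since $\operatorname{gap}(J)^{-1}=O(N^2)=O(V^{2/D})$ and $D>6$, the second gives \eqref{S}. So all of Theorem \ref{main} applies. By \cite{HH}, $p_c(\mathbb{Z}^D)=p_c(1+O(V^{-1/3}))$. Changing the reference point from $p_c$ to $p_c(\mathbb{Z}^D)$ therefore alters $w_N'$ by a bounded amount, and Theorem \ref{examples}(a) follows.

\subsection{The hypercube}

Here $\Omega=N$ and $\operatorname{gap}(J)=2/N$, so Assumption \ref{assu} holds. Moreover, for $L\to\infty$, \eqref{lace} and \eqref{diff} show that $\nabla\to0$ and $\chi'/\chi^2\to1$, uniformly for $\beta\le\beta_c-LV^{-1/3}$. Integrating, we find that $\beta_c\to1$ and $Ls(-L)\to1$ for slow $L$.

It follows that $\kappa_N\to1$ by \eqref{kappa}, that $\alpha_N\to1$ by \eqref{tree} and \eqref{CR}, that $b^d,b^R\to1$ by \eqref{bbound}, and that $e_N\to2$ by Proposition \ref{mult}. Thus Theorem \ref{main} holds with
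\[m_N=\ell_N=r_N=c_N=1.\]

Suppose $\Lambda_N(\lam_N)\to\Lambda$. Proposition \ref{masses}, \eqref{small} and the boundedness of $\E\sigma_2^2$ give $s(\lam_N)\to\E\sum_i(\xi_i^\Lambda)^2$. This limit is strictly increasing in $\Lambda$, because $(\xi^\Lambda)_{\Lambda\in\mathbb{R}}$ can be realized as a multiplicative coalescent \cite{Ald}. Since $\chi$ is increasing in $p$, the hypothesis of Theorem \ref{examples}(b) forces $\Lambda_N(\lam_N)\to\Lambda$. This proves Theorem \ref{examples}(b).

\appendix
\section{Appendix: Proof of Lemma \ref{balls}}

The arguments here are adapted from \cite{KN,NP}. Distances are unscaled, and we omit integer parts of large radii. Write $B(v,r)$ and $\partial B(v,r)$ for the intrinsic closed ball and sphere. Let $\Gamma(r)$ be the supremum of $\PP(\partial B(v,r)\ne\emptyset)$ over vertices $v$ and over subgraphs of $G^N$ on which the percolation is performed. Stop a breadth-first exploration at a sphere with at most $k$ vertices. The conditional probability that it continues for $r$ more levels is then at most $k\Gamma(r)$.

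Suppose that a cluster reaches distance $3r$ and has at most $\zeta r^2$ vertices. Some sphere with radius in $[r,2r]$ then has at most $\zeta r$ vertices. Stopping at the first such sphere and using \eqref{tail}, we obtain
\[\Gamma(3r)\le\zeta r\Gamma(r)^2+C\zeta^{-1/2}r^{-1}.\]
Take $\zeta=C_0^{-4/3}$ with $C_0$ large. Then $\Gamma(r)\le C_0/r$ implies $\Gamma(3r)\le C_0/(3r)$. By induction and monotonicity,
\begin{equation}\label{arm}
\Gamma(r)\le C/r
\end{equation}
for all $r\ge1$, in $\omega_\lam$ and at all earlier times.

\begin{proof}[Proof of Lemma \ref{balls}(a)]
Work in $\omega_{-L}$. Stop the exploration at radius $j$, and average over $j\in[r,2r]$. By \eqref{paths} and \eqref{arm}, for each $k$,
\[\PP(\partial B(v,3r)\ne\emptyset)\le\frac{\Gamma(r)}{r}\sum_u\PP(r\le d(v,u)<\infty)\le\frac{C_k}{r}\Big(\frac\chi r\Big)^{k+1}.\]
In a blob of diameter at least $6r$, this event holds at every vertex. Take $r=L^{-3/4}V^{1/3}/6$ and multiply by $V/(\eta V^{2/3})$. The expected number of such blobs is at most $C_kL^{27/4-(k+1)/4}$, which tends to zero for $k=30$.
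\end{proof}

\begin{proof}[Proof of Lemma \ref{balls}(b)]
Put $r_k=2^{-k}V^{1/3}$ and $n_k=8^{-k}V^{2/3}$. Call $v$ \emph{$k$-thin} if $B(v,r_k)\ne C_\lam(v)$ and $|B(v,r_k)|\le n_k$. No vertex is $k$-thin once $n_k<r_k$. We therefore only need radii of order at least $V^{1/6}$.

Suppose that $v$ is $k$-thin but not $(k+1)$-thin. Then $B(v,r_{k+1})$ has more than $n_{k+1}$ vertices. For each such vertex $u$, the ball $B(u,r_{k+1})$ has at most $n_k$ vertices and is not the whole cluster.

We bound the probability of this last event for a fixed $u$. Let $r=r_{k+1}/11$. Each of the five intervals $[(2j-1)r,2jr]$, $1\le j\le5$, contains the radius of a sphere with at most $n_k/r$ vertices, and the exploration continues for at least $r$ levels beyond it. Stop at the first such sphere in each interval. By \eqref{arm}, the probability is at most
\[\Gamma(r)\Big(\frac{n_k}{r}\Gamma(r)\Big)^5\le\frac Cr2^{-5k}.\]
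By Markov's inequality, the probability that some vertex is $k$-thin but not $(k+1)$-thin is at most $CV2^{-5k}/(n_{k+1}r)\le C2^{-k}$.

Summing over $k\ge k_0$, we see that with probability at least $1-C2^{-k_0}$ no vertex is $k_0$-thin. On this event, every ball of radius $r_{k_0}$ is either a whole cluster or has mass at least $8^{-k_0}$. Taking $k_0$ large proves the claim.
\end{proof}

\end{document}
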